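\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cone}{cone}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cut}{\backslash\backslash}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Lower bounds on $L^2$-torsion]{Lower bounds on the $L^2$-torsion of Haken manifolds in odd dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the signed $L^2$-torsion of a closed odd-dimensional manifold is at least half that of the manifold obtained by cutting along a $\pi_1$-injective hypersurface and doubling. The hypersurface and the double are assumed to be of determinant class, and to have the $L^2$-Betti numbers predicted by Singer's conjecture. The proof uses an exact formula for determinants on the Bass--Serre tree. In dimension three this gives the volume inequality of Agol, Storm and Thurston for Haken manifolds, without Ricci flow. Corollaries in all odd dimensions include a Riemann--Hurwitz inequality for Gromov--Thurston manifolds, which establishes L\"uck's positivity conjecture for them, and a lower bound for the effect of drilling.
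\end{abstract}

\maketitle

\section{Introduction}

This paper extends to all odd dimensions the volume inequality of Agol, Storm and Thurston for Haken 3-manifolds. They showed \cite{AST} that if $\Sigma$ is an incompressible surface in a closed hyperbolic 3-manifold $M$, then
\begin{equation}\label{ast}
\Vol(M)\geq \tfrac12 V_3\|D(M\cut\Sigma)\|.
\end{equation}
Here $D(M\cut\Sigma)$ is obtained by cutting $M$ along $\Sigma$ and doubling, and $V_3\|\cdot\|$ is the total volume of the hyperbolic pieces. Their argument makes $\Sigma$ minimal and applies Perelman's monotonicity to the double. They asked for a proof without Ricci flow and proposed two routes to one. The second route, an entropy conjecture, was later disproved by Kazaras, Song and Xu \cite{KSX}. Calegari, Freedman and Walker \cite{CFW} viewed (\ref{ast}) as a ``topological Cauchy--Schwarz inequality'', and used it to prove positivity of the universal pairing.

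By a theorem of L\"uck and Schick \cite{LS}, both sides of (\ref{ast}) are $L^2$-torsions. For a manifold of dimension $2k+1$, write $\V(M)=(-1)^k\rho^{(2)}(M)$ for the signed $L^2$-torsion. For closed hyperbolic manifolds this is a positive multiple of the volume \cite{HeS}, and it is unaffected by the choice of metric, so it serves as a volume for other manifolds. L\"uck conjectured that $\V(M)$ is defined and positive whenever $M$ is closed and negatively curved \cite[Conj.~11.3]{Lu}. The usual sum formula computes $\V$ when $M$ is cut along an $L^2$-acyclic hypersurface, such as a torus. For a general hypersurface there is a correction term, the logarithm of a Fuglede--Kadison determinant, and it is lower bounds on such determinants that are hard to obtain.

Our main result, theorem \ref{main}, is that
$$\V(M)\geq\tfrac12\V(D(M\cut\Sigma))$$
for a $\pi_1$-injective hypersurface $\Sigma$ in any odd dimension. The hypotheses are vanishing and determinant class conditions on $\Sigma$ and on the double. That $\V(M)$ is defined is part of the conclusion. In dimension three the hypotheses always hold, and we obtain (\ref{ast}) from Thurston's hyperbolization theorem and \cite{LS}. We do not recover the statement of \cite{AST} about metrics with a scalar curvature bound, or its rigidity clause.

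One consequence concerns the negatively curved manifolds of Gromov and Thurston \cite{GT}. These are $d$-fold cyclic covers $M_d$ of a hyperbolic manifold $M$, branched along a totally geodesic submanifold $\Lambda$ of codimension two. We show in corollary \ref{gt} that in every odd dimension, and for every $d$,
$$\V(M_d)\geq d\,\V(M)+(d-1)\V(\Lambda)>0.$$
Thus L\"uck's conjecture holds for these manifolds, with no assumption on pinching. The vanishing of their $L^2$-Betti numbers was studied by Avramidi, Okun and Schreve \cite{AOS}, who established it under restrictions on $d$. A second consequence, corollary \ref{drill}, is that drilling out $\Lambda$ raises $\V$ by at least $\V(\Lambda)$.

The method is as follows. Each piece of $M\cut\Sigma$ determines a Lagrangian subspace in the $L^2$-homology of its boundary. These subspaces assemble into a unitary operator $U$ on the Bass--Serre tree, and the correction term is $\ln\det(1-U)$. Terms of this shape are familiar from gluing formulae for ordinary torsion, see for instance \cite{Has}. We write the determinant as a product of local factors and compare it, by Jensen's inequality, with a convex function whose minimum is realized by the double. The local formula is a version of the Bethe free energy. The recursion behind it is known in free probability as subordination \cite{Bi,Vo,BMS}, and related variational formulae for determinants appear in \cite{AJ,CBG,Ka}. Okun and Schreve \cite{OS} used cutting along hypersurfaces to study $L^2$-Betti numbers, and Ben Aribi, Friedl and Herrmann \cite{BFH} studied the $L^2$-torsion of a 3-manifold cut along a surface. Earlier volume bounds that avoid Ricci flow include Agol's estimate by guts \cite{Ag} and the bound on renormalized volume in \cite{BBB}.

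Section 2 states the main theorem and deduces (\ref{ast}). Section 3 collects facts about determinants. The proof occupies sections 4--7. Section 8 treats branched covers and drilling, section 9 treats cubulated manifolds, and section 10 lists some problems.

\section{Definitions and the main theorem}

Manifolds are compact, oriented, and smooth or PL, and they need not be connected. Throughout, $k\geq1$. A hypersurface $\Sigma\subset M$ is closed, embedded and two-sided. It is \emph{$\pi_1$-injective} if each of its components is. We write $M\cut\Sigma$ for $M$ cut open along $\Sigma$, and $DA$ for the double of $A$ along its boundary.

Our conventions for $L^2$-invariants are those of \cite{Lu}. They are computed on the universal cover of each component and then added. A morphism of finitely generated Hilbert modules is of \emph{determinant class} if $\ln\lambda$ is integrable for the spectral measure of its absolute value on $(0,\infty)$. A finite complex is of determinant class if all its differentials $c_j$ are, and then
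$$\rho^{(2)}=-\sum_j(-1)^j\ln\det c_j.$$
Every finite CW complex with sofic (for example, residually finite) fundamental group is of determinant class \cite{ES}. A complex is \emph{det-acyclic} if it is of determinant class and its reduced $L^2$-homology vanishes.

\begin{definition}
If $M$ is a det-acyclic manifold of dimension $2k+1$, let $\V(M)=(-1)^k\rho^{(2)}(M)$.
\end{definition}

This number does not depend on the triangulation. A closed hyperbolic manifold has $L^2$-homology only in the middle dimension, and
\begin{equation}\label{hyp}
\V(M)=c_k\Vol(M),\qquad c_k>0,\quad c_1=\tfrac1{6\pi},
\end{equation}
when its dimension is $2k+1$ \cite[Thms.~1.62 and 3.152]{Lu}. The circle is det-acyclic with $\V(S^1)=0$.

\medskip
\noindent{\bf Theorem \ref{main}.}
{\it Let $M$ be a closed $(2k+1)$-manifold and $\Sigma\subset M$ a $\pi_1$-injective hypersurface. Suppose that
\begin{enumerate}
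\item[(i)] $\Sigma$ is of determinant class, and $b_j^{(2)}(\Sigma)=0$ whenever $j-k$ is odd;
\item[(ii)] $D(M\cut\Sigma)$ is det-acyclic.
\end{enumerate}
Then $M$ is det-acyclic, and $\V(M)\geq\frac12\V(D(M\cut\Sigma))$.}
\medskip

Equality holds when $M$ is itself a double along $\Sigma$. For aspherical manifolds, the vanishing in (i) and (ii) is predicted by Singer's conjecture; see \cite{OAI,SV} for recent work on that conjecture, none of which is used below.

\begin{cor}\label{three}
Let $M$ be a closed irreducible 3-manifold and $\Sigma\subset M$ a nonempty $\pi_1$-injective surface with no sphere components. Then $\|M\|\geq\frac12\|D(M\cut\Sigma)\|$.
\end{cor}
\begin{proof}
Surface groups are residually finite, and $b^{(2)}_0(\Sigma)=b^{(2)}_2(\Sigma)=0$. We may assume $M$ is connected. Then $M$ and the components of the double are Haken, so they have geometric decompositions by Thurston's theorem. Hence they are det-acyclic, with $\V=V_3\|\cdot\|/6\pi$ \cite{LL,LS}. Apply theorem \ref{main}.
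\end{proof}

\section{Determinants and mapping cones}

Let $T$ be a morphism between finitely generated Hilbert $G$-modules of equal dimension. Set
$$\Delta(T)=\exp\int_{[0,\infty)}\ln\lambda\,d\mu_{|T|}(\lambda)\in[0,\infty),$$
where $\mu_{|T|}$ is the spectral measure defined by the von Neumann trace. Thus $\Delta(T)>0$ exactly when $T$ is a weak isomorphism of determinant class. The function $\Delta$ is multiplicative, and is unchanged by taking adjoints or by inducing to a larger group \cite[Thm.~3.14]{Lu}. If $\|T\|<1$, then $\ln\Delta(1-T)=\operatorname{Re}\tr\log(1-T)$.

\begin{lem}\label{cone}
Let $f:C\to C'$ be a map of finite complexes of finitely generated Hilbert $G$-modules, with $C$ of determinant class.
\begin{enumerate}
\item If $\cone(f)$ is det-acyclic, then $C'$ is of determinant class.
\item If $C'$ is of determinant class, then $\cone(f)$ is det-acyclic if and only if every $H_j(f)$ is a weak isomorphism of determinant class. In that case
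$$\rho^{(2)}(\cone f)=\rho^{(2)}(C')-\rho^{(2)}(C)+\sum_j(-1)^j\ln\Delta(H_j(f)).$$
\end{enumerate}
\end{lem}
\begin{proof}
Part (2) is \cite[Thm.~3.35(5)]{Lu}. For (1), let $\mathcal M$ be the finite von Neumann algebra of endomorphisms of $C\oplus C'$. The affiliated operators $T$ with $\tr\ln^+|T|<\infty$ form an algebra $\mathcal M^\Delta$ \cite{HaS}. A bounded operator $d$ is of determinant class exactly when its partial inverse $d^+$ lies in $\mathcal M^\Delta$.

The partial inverse of the differential contracts $\cone(f)$, so $f$ has a chain homotopy inverse $g$ over $\mathcal M^\Delta$. In the same way, the identity of $C$ is homotopic over $\mathcal M^\Delta$ to the harmonic projection $p$. If $d$ is the differential of $C'$, we get $1=fpg+dh+hd$ with $h\in\mathcal M^\Delta$. Since $dfp=0$, this gives $d=dhd$. Therefore $d^+=(d^+d)\,h\,(dd^+)$, and this lies in $\mathcal M^\Delta$ because the outer factors are projections.
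\end{proof}

We will also use the sum and product formulae \cite[Thm.~3.96]{Lu}. A union of det-acyclic spaces along det-acyclic subspaces, all $\pi_1$-injective, is det-acyclic, and $\rho^{(2)}$ obeys inclusion--exclusion. If $Y$ is det-acyclic and $Y'$ is any finite complex, then $Y\times Y'$ is det-acyclic and $\rho^{(2)}(Y\times Y')=\chi(Y')\rho^{(2)}(Y)$.

\section{A determinant formula on trees}\label{trees}

Let $G$ act cocompactly and without inversions on a tree $\mathcal T$. Edges are oriented: $e$ runs from $o(e)$ to $t(e)$, and $\bar e$ is its reverse. Suppose we are given Hilbert spaces $H_e$ and a unitary action of $G$ on
$$\HH=\bigoplus_e H_e$$
with $gH_e=H_{ge}$, such that each $H_e$ is a finitely generated Hilbert module over the stabilizer of $e$. Then $\HH$ is a finitely generated Hilbert $G$-module. The trace of an equivariant operator depends only on its diagonal blocks $H_e\to H_e$. For a vertex $v$, put
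$$\In_v=\bigoplus_{t(e)=v}H_e,\qquad \Out_v=\bigoplus_{o(e)=v}H_e .$$

\begin{definition}
An equivariant operator $X$ on $\HH$ is a \emph{scattering operator} if $X(\In_v)\subset\Out_v$ for every $v$. An equivariant operator is an \emph{edge operator} if it preserves each $H_e\oplus H_{\bar e}$. An edge operator is \emph{odd} if it maps each $H_e$ into $H_{\bar e}$.
\end{definition}

Choose invariant signs $\eps(e)=-\eps(\bar e)=\pm1$, and regard $\eps$ as an operator on $\HH$. An edge operator is odd if and only if it anticommutes with $\eps$. For an equivariant operator $T$, let $E(T)$ be the edge operator obtained by compressing $T$ to each $H_e\oplus H_{\bar e}$. The map $E$ preserves positivity and the trace, and commutes with left and right multiplication by edge operators.

In this section and the next, $X$ is a scattering operator with $\|X\|<1$. Removing the edge $e$ splits $\mathcal T$ in two. Let $\mathcal T_e$ be the half containing $t(e)$. Let $P_e$ be the projection onto $H_e$, and $Q_e$ the projection onto the sum of the $H_f$ with $f$ in $\mathcal T_e$. Summing $\In_v$ and $\Out_v$ over the vertices of $\mathcal T_e$ shows that
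\begin{equation}\label{half}
X(P_e+Q_e)=(P_{\bar e}+Q_e)X.
\end{equation}
Define
$$z_e=P_{\bar e}X(1-Q_eX)^{-1}P_e:H_e\to H_{\bar e}.$$
One may think of $z_e$ as the echo of a signal sent along $e$.

If $x\in H_e$ and $y=(1-Q_eX)^{-1}x=x+Q_eXy$, then
$$\|z_ex\|^2+\|Q_eXy\|^2=\|Xy\|^2\leq\|X\|^2\left(\|x\|^2+\|Q_eXy\|^2\right).$$
So $Z=\bigoplus z_e$ is an odd edge operator with $\|Z\|\leq\|X\|<1$. Put
$$K=X(1-ZX)^{-1}.$$
Note that $ZX$ preserves each $\In_v$, and $K$ maps $\In_v$ into $\Out_v$.

\begin{lem}\label{resolvent}
We have $E(K)=Z(1-Z^2)^{-1}$ and $\tr(1-X)^{-1}=\tr(1-ZX)^{-1}$.
\end{lem}
\begin{proof}
Write $y_e=P_ey$. We first observe that
\begin{equation}\label{echo}
Q_e(y-Xy)=0\quad\Longrightarrow\quad P_{\bar e}Xy=z_ey_e .
\end{equation}
Indeed, by (\ref{half}) the vector $y'=(P_e+Q_e)y$ satisfies $y'=y_e+Q_eXy'$, and $P_{\bar e}Xy=P_{\bar e}Xy'$.

Let $s\in H_e$, let $v=t(e)$, and let $y=(1-X)^{-1}s$, so that $y=s+Xy$. For each edge $f$ leaving $v$ we have $Q_fs=0$, so (\ref{echo}) gives
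\begin{equation}\label{star}
y_{\bar f}=s_{\bar f}+z_fy_f .
\end{equation}
Let $y_{\rm in}$ and $y_{\rm out}$ be the components of $y$ in $\In_v$ and $\Out_v$. Then (\ref{star}) reads $y_{\rm in}=s+Zy_{\rm out}$, and also $y_{\rm out}=Xy_{\rm in}$. Hence
$$y_{\rm in}=(1-ZX)^{-1}s,\qquad y_{\rm out}=Ks.$$
By the first equation, $(1-X)^{-1}$ and $(1-ZX)^{-1}$ have the same diagonal blocks, and so the same trace.

Since $Q_es=0$, (\ref{echo}) also gives $y_{\bar e}=z_ey_e$. Combining this with (\ref{star}) for $f=\bar e$ gives $y_{\bar e}=Z(1-Z^2)^{-1}s$. This is the component of $Ks$ in $H_{\bar e}$. The component of $Ks$ in $H_e$ is zero, since $Ks\in\Out_v$.
\end{proof}

\begin{prop}\label{bethe}
$\ln\Delta(1-X)=\ln\Delta(1-ZX)-\frac12\ln\Delta(1-Z^2)$.
\end{prop}
\begin{proof}
Let $Z_t$ and $K_t$ be the operators associated with $tX$, for $0\leq t\leq1$. They are given by norm convergent power series in $t$. For $t>0$, the derivative of
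$$\tr\log(1-tZ_tX)-\tfrac12\tr\log(1-Z_t^2)$$
is
$$-t^{-1}\tr\left((1-tZ_tX)^{-1}-1\right)-\tr\left(\dot Z_t\left(K_t-Z_t(1-Z_t^2)^{-1}\right)\right).$$
Since $\dot Z_t$ is an edge operator, the second term vanishes by lemma \ref{resolvent}. By the same lemma, the first term is the derivative of $\tr\log(1-tX)$. Both functions vanish at $t=0$, so they agree at $t=1$. Now take real parts.
\end{proof}

\section{Bounding $\Delta(1-X)$}

The operator $Z$ is usually not self-adjoint. We compare the right side of proposition \ref{bethe} with its values at self-adjoint operators. For a self-adjoint edge operator $W$ with $\|W\|<1$, define
$$F_X(W)=\ln\Delta(1-WX)-\tfrac12\ln\Delta(1-W^2).$$
The substitution $S=(1+W)(1-W)^{-1}$ identifies these $W$ with the positive invertible edge operators $S$.

\begin{prop}\label{lower}
There is an odd self-adjoint edge operator $W$ with $\|W\|<1$ and $F_X(W)\leq\ln\Delta(1-X)$.
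\end{prop}
\begin{proof}
Consider the positive invertible edge operators
$$J=1-ZZ^*,\qquad \Gamma=(1-Z^2)^{-1}J(1-Z^{*2})^{-1},\qquad \Gamma_\pm=(1\pm Z)\Gamma(1\pm Z)^* .$$
The equation $S\Gamma_-S=\Gamma_+$ has a unique positive solution,
$$S=\Gamma_-^{-1/2}\left(\Gamma_-^{1/2}\Gamma_+\Gamma_-^{1/2}\right)^{1/2}\Gamma_-^{-1/2}.$$
Let $W=(S-1)(S+1)^{-1}$. Conjugation by $\eps$ negates $Z$, so it exchanges $\Gamma_+$ and $\Gamma_-$. By uniqueness it inverts $S$. Thus $W$ is odd. The equation for $S$ says that
$$\Psi_0:=(1-W)\Gamma_+(1-W)=(1+W)\Gamma_-(1+W).$$
Taking the geometric mean of the determinants of these two expressions gives
\begin{equation}\label{psi}
\Delta(\Psi_0)=\Delta(1-W^2)\,\Delta(J)\,\Delta(1-Z^2)^{-1}.
\end{equation}

For an equivariant operator $L$, define
\begin{align*}
Y(L)&=1+(Z-W)L,\\
\Pi(L)&=(1+LZ)(1+LZ)^*-LL^*=1+LZ+Z^*L^*-LJL^*,\\
\Psi(L)&=Y(L)\,J\,Y(L)^*+(Z-W)\,\Pi(L)\,(Z-W)^* .
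\end{align*}
The terms of $\Psi(L)$ which are quadratic in $L$ cancel. What remains is affine in $L$ and $L^*$, with edge operators as coefficients. Therefore $E(\Psi(K))=\Psi(K_0)$, where $K_0=E(K)=Z(1-Z^2)^{-1}$. We have $Y(K_0)=(1-WZ)(1-Z^2)^{-1}$ and $\Pi(K_0)=\Gamma$, so
$$\Psi(K_0)=(1-WZ)\Gamma(1-WZ)^*+(Z-W)\Gamma(Z-W)^*.$$
Since $(1-WZ)\pm(Z-W)=(1\mp W)(1\pm Z)$, the parallelogram law shows that this is the average of the two expressions for $\Psi_0$. Hence $E(\Psi(K))=\Psi_0$.

Next, $K=(1+KZ)X$, so
$$\Pi(K)=(1+KZ)(1-XX^*)(1+KZ)^*\geq0 .$$
Put $Y=Y(K)=(1-WX)(1-ZX)^{-1}$. We conclude that $E(YJY^*)\leq\Psi_0$. The inequality $\ln\lambda\leq\lambda-1$ now gives
$$\ln\Delta\left(\Psi_0^{-1/2}YJY^*\Psi_0^{-1/2}\right)\leq\tr\left(\Psi_0^{-1/2}E(YJY^*)\Psi_0^{-1/2}-1\right)\leq0 .$$
By (\ref{psi}) this means that
$$\frac{\Delta(1-WX)^2}{\Delta(1-ZX)^2}\leq\frac{\Delta(1-W^2)}{\Delta(1-Z^2)} ,$$
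and proposition \ref{bethe} finishes the proof.
\end{proof}

The opposite inequality holds, for every $W$, in the presence of reflections.

\begin{definition}
The scattering operator $X$ is \emph{reflective} if for each edge $e$ there are an automorphism $\sigma$ of $\mathcal T$ with $\sigma e=\bar e$ and a unitary $R$ on $\HH$ such that
$$R(H_f)=H_{\overline{\sigma f}}\ \text{ for all } f,\qquad R=1\ \text{ on } H_e\oplus H_{\bar e},\qquad RXR^{-1}=X^*.$$
Neither $\sigma$ nor $R$ is required to be equivariant.
\end{definition}

\begin{prop}\label{upper}
If $X$ is reflective, then $\ln\Delta(1-X)\leq F_X(W)$ for every self-adjoint edge operator $W$ with $\|W\|<1$.
\end{prop}
\begin{proof}
We have $RQ_eR^{-1}=Q_{\bar e}$. Conjugating the definition of $z_e$ by $R$ gives
$$z_e=P_{\bar e}X^*(1-Q_{\bar e}X^*)^{-1}P_e=z_{\bar e}^* .$$
So $Z$ is self-adjoint, and $\ln\Delta(1-X)=F_X(Z)$ by proposition \ref{bethe}. The derivative of $F_X$ at $Z$ in the direction $\dot W$ is
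$$-\operatorname{Re}\tr\left(\dot W\left(K-Z(1-Z^2)^{-1}\right)\right),$$
which is zero by lemma \ref{resolvent}. We show that this critical point is a minimum.

Put $a=\frac12(1+X)$, $b=\frac12(1-X)$, and $c=a^*b+b^*a=\frac12(1-X^*X)\geq0$. Since $1-WX=(1-W)a+(1+W)b$, we have
$$N(S):=(1-WX)^*(1-W^2)^{-1}(1-WX)=a^*S^{-1}a+b^*Sb+c,$$
and $2F_X(W)=\ln\Delta(N(S))$. Let $S_0$ correspond to $Z$ and $S_1$ to $W$. Join them by the path $S_t=S_0^{1/2}e^{tB}S_0^{1/2}$, $t\in\mathbb R$, where $B$ is a self-adjoint edge operator. With $N_0=N(S_0)$, set
$$\alpha=S_0^{-1/2}aN_0^{-1/2},\qquad \beta=S_0^{1/2}bN_0^{-1/2},\qquad \gamma=c^{1/2}N_0^{-1/2}.$$
Then $\alpha^*\alpha+\beta^*\beta+\gamma^*\gamma=1$, and
$$N_0^{-1/2}N(S_t)N_0^{-1/2}=\alpha^*e^{-tB}\alpha+\beta^*e^{tB}\beta+\gamma^*\gamma .$$
The logarithm is operator concave. By Jensen's operator inequality \cite{HP}, the logarithm of the right side is at least $t(\beta^*B\beta-\alpha^*B\alpha)$. Taking traces gives
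$$\ln\Delta(N(S_t))-\ln\Delta(N_0)\geq t\lambda\qquad\text{for all real } t,$$
for some constant $\lambda$. The left side and its derivative vanish at $t=0$, so $\lambda=0$. Setting $t=1$ gives $F_X(W)\geq F_X(Z)$.
\end{proof}

\section{The scattering operator of a splitting}

Let $M$ and $\Sigma$ satisfy the hypotheses of theorem \ref{main}, and put $A=M\cut\Sigma$. We may assume that $M$ is connected and $\Sigma$ is nonempty. Triangulate $M$ with $\Sigma$ as a subcomplex. This triangulates $A$, and $\partial A$ consists of two copies of $\Sigma$.

Let $M'$ be either $M$ or a component of $DA$. In both cases $M'$ is a graph of spaces $A'\cup(\Sigma'\times[0,1])$. The components of $A'$ and $\Sigma'$ are copies of components of $A$ and $\Sigma$, and they are $\pi_1$-injective in $M'$. Let $G=\pi_1M'$, and let $\mathcal T$ be the Bass--Serre tree. A vertex $v$ corresponds to a component $A_v$ of the preimage of $A'$ in the universal cover. An edge $e$ corresponds to a component $\Sigma_e$ of the preimage of $\Sigma'$, which we orient as part of $\partial A_{t(e)}$. All the $A_v$ and $\Sigma_e$ are simply connected. Write $H(\cdot)$ for reduced $\ell^2$-homology with complex coefficients, summed over all degrees.

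By hypothesis (i), $H(\Sigma_e)$ lies in degrees congruent to $k$ modulo 2. So $i^k$ times the sesquilinear intersection form is a Hermitian form $q_e$ on $H(\Sigma_e)$. By Poincar\'e duality, $q_e$ is represented in the cellular inner product by a bounded invertible self-adjoint operator $I_e$. Reversing $e$ reverses the orientation, so $I_{\bar e}=-I_e$. Let $H_e$ be the positive spectral subspace of $I_e$. From now on we give $H(\Sigma_e)$ the inner product $\langle|I_e|\,\cdot\,,\cdot\,\rangle$. Then
$$H(\Sigma_e)=H_e\oplus H_{\bar e},\qquad q_e(x,x)=\|x_e\|^2-\|x_{\bar e}\|^2 .$$
We are now in the setting of section \ref{trees}. The space $\HH$ is the homology of the full preimage of $\Sigma'$. Also $H(\partial A_v)=\In_v\oplus\Out_v$, and the intersection form is positive on the first summand and negative on the second.

\begin{lem}\label{lagrangian}
The manifold $A$ is of determinant class, and $b^{(2)}_j(A)=0$ when $j-k$ is odd. For each vertex $v$, the map $\iota_v:H(\partial A_v)\to H(A_v)$ has dense image, and
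$$\ker\iota_v=\{(x,-U_vx):x\in\In_v\}$$
for a unique unitary $U_v:\In_v\to\Out_v$.
\end{lem}
\begin{proof}
Let $A_0$ be a component of $A$. With coefficients in $\ell^2(\pi_1DA_0)$, the chain complex of $DA_0$ is the cone of the map $C(\partial A_0)\to C(A_0)\oplus C(A_0)$. This cone is det-acyclic by (ii), so $A_0$ is of determinant class by lemma \ref{cone}(1). Moreover, the map is a weak isomorphism on homology. Thus $b_j^{(2)}(\partial A_0)=2b_j^{(2)}(A_0)$, and the map to each summand has dense image. Induction preserves dimensions, so $\iota_v$ has dense image, and its kernel has half the dimension of $H(\partial A_v)$ over the stabilizer of $v$.

The homology sequence of a pair is weakly exact \cite[Thm.~1.21]{Lu}. So the classes $\partial y$ with $y\in H(A_v,\partial A_v)$ are dense in $\ker\iota_v$. The intersection pairings satisfy $\partial y\cdot x=\pm\,y\cdot\iota_vx$ on homogeneous classes, so $\ker\iota_v$ is isotropic. That is, $\|x\|=\|x'\|$ for every $(x,x')\in\ker\iota_v$. Hence $\ker\iota_v$ is the graph of an isometry between closed submodules of $\In_v$ and $\Out_v$. Each of these has dimension $\frac12(\dim\In_v+\dim\Out_v)$, so they are all of $\In_v$ and $\Out_v$.
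\end{proof}

Let $U=\bigoplus_vU_v$. It is a unitary scattering operator on $\HH$. We write $U_M$ and $U_{DA}$ to distinguish the two cases. Quantities such as $\ln\Delta(1-U_{DA})$ are summed over the components of $DA$.

\begin{prop}\label{gluing}
The manifold $M'$ is det-acyclic if and only if $\Delta(1-U)>0$. There is a real number $\kappa$ such that
$$\V(DA)=2\kappa+\ln\Delta(1-U_{DA}),\qquad \V(M)=\kappa+\ln\Delta(1-U_M),$$
where the second formula holds if $M$ is det-acyclic.
\end{prop}
\begin{proof}
The $\ell^2$-chain complex of $M'$ is the cone of $f=i_1-i_0:C(\Sigma')\to C(A')$, where $i_0$ and $i_1$ are the attaching maps. Take $\eps(e)=1$ when $e$ crosses $[0,1]$ in the positive direction. Let $x\in\HH$ and $y=\eps x$. The component of $H(f)x$ in $H(A_v)$ is the image under $\iota_v$ of
$$\sum_{t(e)=v}\eps(e)(x_e+x_{\bar e})=(y_{\rm in},-y_{\rm out})\in\In_v\oplus\Out_v .$$
The map $(p,p')\mapsto-(U_vp+p')/\sqrt2$ identifies $H(\partial A_v)/\ker\iota_v$ isometrically with $\Out_v$. Let $\bar\iota_v:\Out_v\to H(A_v)$ be the weak isomorphism induced by $\iota_v$, and let $\bar\iota=\bigoplus\bar\iota_v$. Then
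\begin{equation}\label{factor}
H(f)=2^{-1/2}\;\bar\iota\,(1-U)\,\eps .
\end{equation}

The number $\Delta(\bar\iota)$ is a product of one factor for each component of $A'$. Each factor depends only on the corresponding triangulated component of $A$, and not on its orientation. When $M'$ is a component of $DA$, hypothesis (ii) and lemma \ref{cone}(2) give $\Delta(H(f))>0$. By (\ref{factor}), all of these factors are therefore positive. The first assertion now follows from (\ref{factor}) and lemma \ref{cone}(2).

All the homology lies in degrees congruent to $k$. So lemma \ref{cone}(2) gives $\V(M')=\kappa(M')+\ln\Delta(1-U)$, where
$$\kappa(M')=(-1)^k\left(\rho^{(2)}(A')-\rho^{(2)}(\Sigma')\right)+\ln\Delta(\bar\iota)+\tfrac12\ln\Delta(|I|)-\tfrac{\ln2}2\dim\HH .$$
Here the torsions are those of the cellular complexes. The operator $|I|$ acts by $|I_e|$ on $H(\Sigma_e)$, and accounts for our change of inner product. Each term is a sum of contributions from the components of $A'$ or $\Sigma'$, independent of orientations and of the gluing. Every component occurs twice as often in $DA$ as in $M$. So we may take $\kappa=\kappa(M)$.
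\end{proof}

\begin{lem}\label{mirror}
For $0<r<1$, the operator $rU_{DA}$ is reflective on each component of $DA$.
\end{lem}
\begin{proof}
Given $e$, lift the reflection of $DA$ to a map $\sigma$ of the universal cover which fixes $\Sigma_e\times\{\frac12\}$ pointwise. It acts on $\mathcal T$ with $\sigma e=\bar e$. On homology it induces a unitary $R$ of $\HH$, which is the identity on $H(\Sigma_e)$. Since $\sigma$ reverses the ambient orientation, $R$ carries $q_f$ to $-q_{\sigma f}$, and so $R(H_f)=H_{\overline{\sigma f}}$. Thus $R$ takes $\In_v$ to $\Out_{\sigma v}$ and $\Out_v$ to $\In_{\sigma v}$. It also takes $\ker\iota_v$ to $\ker\iota_{\sigma v}$. This says that $U_{\sigma v}RU_v=R$ on $\In_v$. Hence $RUR^{-1}=U^{-1}=U^*$.
\end{proof}

\section{Main inequality}

\begin{theorem}\label{main}
Let $M$ be a closed $(2k+1)$-manifold and $\Sigma\subset M$ a $\pi_1$-injective hypersurface. Suppose that
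\begin{enumerate}
\item[(i)] $\Sigma$ is of determinant class, and $b_j^{(2)}(\Sigma)=0$ whenever $j-k$ is odd;
\item[(ii)] $D(M\cut\Sigma)$ is det-acyclic.
\end{enumerate}
Then $M$ is det-acyclic, and
$$\V(M)\geq\tfrac12\V(D(M\cut\Sigma)).$$
\end{theorem}
\begin{proof}
Fix $0<r<1$. Proposition \ref{lower} provides an odd self-adjoint $W$ with
$$F_{rU_M}(W)\leq\ln\Delta(1-rU_M).$$
Such a $W$ amounts to one equivariant operator on the homology of the universal cover of each component of $\Sigma$. Every component of $\partial A$ is a copy of a component of $\Sigma$. So the same operators define an odd self-adjoint edge operator $W'$ for $DA$. We claim that
\begin{equation}\label{twice}
F_{rU_{DA}}(W')=2F_{rU_M}(W).
\end{equation}

First, $\ln\Delta(1-W'^2)=2\ln\Delta(1-W^2)$, since $\partial A$ is two copies of $\Sigma$. Next, $W$ is odd, so $1-rWU_M$ preserves each $\In_v$. Therefore
$$\ln\Delta(1-rWU_M)=\sum_v\ln\Delta\left((1-rWU_v)|_{\In_v}\right).$$
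The sum has one vertex $v$ for each component of $A$, and each determinant is taken over the stabilizer of $v$. In $DA$, one copy of that component contributes the same term. The other copy has the opposite orientation, so $\In_v$ and $\Out_v$ are exchanged and $U_v$ becomes $U_v^*$. Its contribution is
$$\ln\Delta\left((1-rWU_v^*)|_{\Out_v}\right)=\ln\Delta\left((1-rU_vW)|_{\Out_v}\right)=\ln\Delta\left((1-rWU_v)|_{\In_v}\right),$$
by taking adjoints and using the cyclic property of the trace. This proves (\ref{twice}).

By lemma \ref{mirror} and proposition \ref{upper}, we obtain
$$\ln\Delta(1-rU_{DA})\leq F_{rU_{DA}}(W')=2F_{rU_M}(W)\leq2\ln\Delta(1-rU_M).$$
For $|\lambda|=1$, the quantity $|1-r\lambda|^2/r=|1-\lambda|^2+(1-r)^2/r$ decreases to $|1-\lambda|^2$ as $r$ increases to $1$. By the spectral theorem and monotone convergence, $\ln\Delta(1-rU)$ tends to $\ln\Delta(1-U)\in[-\infty,\infty)$ for any unitary $U$. Hence
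$$\ln\Delta(1-U_{DA})\leq2\ln\Delta(1-U_M).$$
The left side is finite, by (ii) and proposition \ref{gluing}. So the right side is finite too. The same proposition now shows that $M$ is det-acyclic and that $\V(DA)\leq2\V(M)$.
\end{proof}

\section{Branched covers and drilling}

In dimension three, (\ref{ast}) is usually applied by separating the guts from a book of $I$-bundles. The same decomposition works in higher dimensions, and for it we can check the hypotheses of theorem \ref{main}.

\begin{definition}
Let $\Lambda_1,\dots,\Lambda_p$ be closed connected $(2k-1)$-manifolds. For each $j$, let $F_j$ be a compact connected surface with nonempty boundary. Mark $m_j$ disjoint arcs in $\partial F_j$, at least two on each boundary circle. Let $P$ be a $2k$-manifold with $\pi_1$-injective boundary, and suppose $\partial P$ consists of $m_j$ copies of each $\Lambda_j$. A \emph{book} is a manifold
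$$N=\bigsqcup_j(\Lambda_j\times F_j)\ \cup\ (P\times[0,1]),$$
where the components of $\partial P\times[0,1]$ are identified, by product maps, with the sets $\Lambda_j\times(\text{marked arc})$.
\end{definition}

\begin{theorem}\label{guts}
Let $M=A\cup_{\partial}N$ be a closed $(2k+1)$-manifold, where $A$ is hyperbolic with totally geodesic boundary and $N$ is a book in which every $\Lambda_j$ is det-acyclic. Then $M$ is det-acyclic, and
$$\V(M)\geq c_k\Vol(A)+\sum_j\left(\tfrac12m_j-\chi(F_j)\right)\V(\Lambda_j).$$
\end{theorem}
\begin{proof}
We apply theorem \ref{main} to $\Sigma=\partial A=\partial N$. This is a closed hyperbolic $2k$-manifold, so it satisfies (i). It is $\pi_1$-injective in $A$ because it is totally geodesic.

We check that it is also $\pi_1$-injective in $N$. The universal cover of a component of $N$ is a tree of spaces, with pieces $\widetilde\Lambda_j\times\widetilde F_j$ and $\widetilde P\times[0,1]$. A component of its boundary is a union of simply connected pieces $\widetilde\Lambda_j\times(\text{unmarked arc})$, $\widetilde P\times\{0\}$ and $\widetilde P\times\{1\}$, glued along copies of the $\widetilde\Lambda_j$. The incidence graph of these pieces maps to the tree. This map is locally injective, because the two ends of an unmarked arc lie on different marked arcs. So the incidence graph is a tree, and the boundary component is simply connected, as required.

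Now $D(M\cut\Sigma)=DA\sqcup DN$. The manifold $DA$ is closed and hyperbolic, so it is det-acyclic with $\V(DA)=2c_k\Vol(A)$. Let $F_j'$ be the double of $F_j$ along its $m_j$ unmarked arcs, so that $\chi(F_j')=2\chi(F_j)-m_j\leq0$. Then $DN$ is the union of $P\times S^1$ and the $\Lambda_j\times F_j'$ along $\pi_1$-injective copies of $\Lambda_j\times S^1$. By the sum and product formulae, $DN$ is det-acyclic and $\rho^{(2)}(DN)=\sum_j\chi(F'_j)\rho^{(2)}(\Lambda_j)$. Since $\V(\Lambda_j)=(-1)^{k-1}\rho^{(2)}(\Lambda_j)$, this gives
$$\V(DN)=\sum_j\left(m_j-2\chi(F_j)\right)\V(\Lambda_j).$$
So (ii) holds, and theorem \ref{main} gives the result.
\end{proof}

For the next two corollaries, let $M$ be a closed hyperbolic $(2k+1)$-manifold, let $\Sigma\subset M$ be a totally geodesic hypersurface, and let $\Lambda\subset\Sigma$ be a totally geodesic hypersurface of $\Sigma$. Then $\Lambda$ is det-acyclic, and $\V(\Lambda)\geq0$ by (\ref{hyp}). Since both hypersurfaces are two-sided, $\Lambda$ has a neighborhood $\Lambda\times D^2$ which $\Sigma$ meets in $\Lambda\times(\text{diameter})$.

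If $\Lambda$ bounds a submanifold $\Sigma_0$ of $\Sigma$, we may cut $M$ along $\Sigma_0$ and glue $d$ copies cyclically. The result is the Gromov--Thurston manifold $M_d$ \cite{GT}.

\begin{cor}\label{gt}
For every $d\geq1$, the manifold $M_d$ is det-acyclic, and
$$\V(M_d)\geq d\,\V(M)+(d-1)\V(\Lambda)\geq d\,c_k\Vol(M)>0 .$$
\end{cor}
\begin{proof}
A regular neighborhood of the preimage of $\Sigma$ in $M_d$ is a book. Its $\Lambda_j$ are the components of $\Lambda$, each $F_j$ is a disk, and $m_j=2d$. The complement of the book is homeomorphic to $d$ copies of $M\cut\Sigma$, which is hyperbolic with totally geodesic boundary and has volume $\Vol(M)$. Apply theorem \ref{guts}.
\end{proof}

For surfaces the corresponding statement is the Riemann--Hurwitz formula $-\chi(M_d)=-d\chi(M)+(d-1)\chi(\Lambda)$.

\begin{cor}\label{drill}
Let $M_\Lambda$ be the complement of an open tubular neighborhood of $\Lambda$ in $M$. Then $M_\Lambda$ is det-acyclic, and $\V(M_\Lambda)\geq\V(M)+\V(\Lambda)$.
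\end{cor}
\begin{proof}
In $DM_\Lambda$, take a regular neighborhood of the union of $\partial M_\Lambda$ and the two copies of $\Sigma\cap M_\Lambda$. This is a book in which each $F_j$ is an annulus and $m_j=4$. Its complement is two copies of $M\cut\Sigma$. By theorem \ref{guts}, $DM_\Lambda$ is det-acyclic and $\V(DM_\Lambda)\geq2\V(M)+2\V(\Lambda)$.

The hypersurface $\partial M_\Lambda=\Lambda\times S^1$ is $\pi_1$-injective in the book, and hence in $DM_\Lambda$. It is det-acyclic with zero torsion. So $M_\Lambda$ is det-acyclic by lemma \ref{cone}, and $\V(DM_\Lambda)=2\V(M_\Lambda)$.
\end{proof}

When $k=1$, this recovers the non-strict form of Thurston's theorem that drilling increases volume, for geodesics lying in a totally geodesic surface.

\section{Cubulated manifolds}

Theorem \ref{main} may be applied repeatedly along a hierarchy. The result of this section is conditional on a case of Singer's conjecture.

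Let $M$ be a closed $(2k+1)$-manifold with a nonpositively curved PL cubulation. Assume that its hyperplanes $\Sigma_1,\dots,\Sigma_m$ are embedded and two-sided. Assume also that the half-edges at each vertex are dual to distinct hyperplanes, and that two of them span a square whenever their hyperplanes cross. This is a form of the specialness condition of Haglund and Wise \cite{HW}.

For a vertex $v$, let $\mathcal O_v$ be the right-angled reflection orbifold obtained by putting mirrors on the faces of the cell dual to $v$. It depends only on the link of $v$. Define $\V(\mathcal O_v)$ to be $\V$ of a finite manifold cover, divided by the degree.

\begin{cor}\label{cubes}
Suppose that Singer's conjecture holds for closed aspherical manifolds of dimensions $2k$ and $2k+1$ whose fundamental groups embed in right-angled Coxeter groups. Then
$$\V(M)\geq\sum_v\V(\mathcal O_v).$$
\end{cor}
\begin{proof}
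Label each edge by its dual hyperplane. Let $M^0=M$. Obtain $M^i$ from $M^{i-1}$ by cutting along the hyperplanes labelled $i$, which are disjoint and two-sided, and doubling. Half-cubes double to cubes, so $M^i$ is a labelled cube complex with the same labelled vertex links as $M$. It is therefore nonpositively curved, and its hyperplanes are $\pi_1$-injective closed aspherical manifolds.

As in \cite{HW}, the labelling defines a local isometry from $M^i$ to the Davis orbifold of the crossing graph of the $\Sigma_j$. So all the fundamental groups involved embed in a right-angled Coxeter group, and in particular they are residually finite. Thus theorem \ref{main} applies at each step, and $\V(M)\geq2^{-m}\V(M^m)$. The $m$ reflections generate an action of $(\mathbb Z/2)^m$ on $M^m$ with quotient $\bigsqcup_v\mathcal O_v$. Hence $2^{-m}\V(M^m)=\sum_v\V(\mathcal O_v)$.
\end{proof}

This is an odd-dimensional counterpart of the formula $\chi(M)=\sum_v\chi(\mathcal O_v)$.

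\section{Conclusion}

Several problems are left open by this work. In dimension three, $L^2$-torsion and simplicial volume are proportional, so (\ref{ast}) has a second possible generalization, about which our method says nothing.

\begin{question}
Does $\|M\|\geq\frac12\|D(M\cut\Sigma)\|$ hold for every $\pi_1$-injective hypersurface in a closed manifold of any dimension?
\end{question}

We have not analyzed equality in theorem \ref{main}. In dimension three, when $M\cut\Sigma$ is acylindrical, it forces $\Sigma$ to be isotopic to a totally geodesic surface \cite{AST}. Deriving this from proposition \ref{lower} would require control of the operator $W$ as $r\to1$.

Finally, the hypersurface $\Sigma$ plays no part in the conclusions of corollaries \ref{gt} and \ref{drill}, and we expect that it is not needed.

\begin{conjecture}
Let $\Lambda$ be any closed totally geodesic submanifold of codimension two in a closed hyperbolic manifold $M$ of odd dimension. Then $M_\Lambda$ is det-acyclic, and $\V(M_\Lambda)>\V(M)+\V(\Lambda)$.
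\end{conjecture}

\end{document}
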